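\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\om}{\Omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\L}{\mathcal L}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pf}{\noindent{\it Proof :} }
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{An Alexander type theorem without pseudoconvexity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a proper holomorphic self-map of an arbitrary smoothly bounded domain of $\C^2$ is an automorphism as soon as it is smooth up to the boundary. The same holds in $\C^n$ if the boundary is pseudoconvex near its points of infinite type, and in particular for all domains of finite type, pseudoconvex or not.
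\end{abstract}

\section*{Introduction.}

Alexander discovered in 1977 that the ball of $\C^n$, $n\ge2$, has no proper holomorphic self-maps besides its automorphisms \cite{Al}. The same is conjectured for every bounded domain with smooth boundary (see \cite{PSS}). The published cases rest on strict pseudoconvexity \cite{Pi}, real analyticity \cite{BB,HP} or symmetries \cite{Be,CPS,Ja}. Without pseudoconvexity, the closest result is that of Huang and Pan \cite{HP}, for real analytic domains and maps which are smooth up to the boundary. Opshtein proposed to attack the question through the dynamics of the map induced on the boundary \cite{O1,O2}. Following this suggestion, we prove the theorem below. Smooth always means $C^\infty$.

\begin{thm}\label{main}
Let $\om$ be a smoothly bounded domain in $\C^n$, $n\ge2$, and $f$ a proper holomorphic self-map of $\om$ which is smooth up to the boundary. If $n\ge3$, assume that $b\om$ is pseudoconvex in a neighbourhood of each of its points of infinite D'Angelo type. Then $f$ is an automorphism.
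\end{thm}

In $\C^2$, nothing is assumed on the geometry of the boundary. In higher dimension, the statement covers the domains of finite type whatever their Levi form, and the pseudoconvex domains whatever their type. The smoothness of $f$ is automatic when, for instance, $\om$ is pseudoconvex and satisfies Condition R \cite{BC,DF}. We do not settle the whole conjecture: the smoothness of $f$ is assumed, and so is the extra hypothesis for $n\ge3$. The latter is used only in lemma \ref{closed}.

To work without pseudoconvexity we need the following Hopf lemma. It is classical for pseudoconvex domains \cite{Fo}; see \cite{BR} for minimal points.

\begin{thm}\label{hopf}
Let $f:\om\to\om'$ be a proper holomorphic map between smoothly bounded domains of $\C^n$, smooth up to the boundary. If $\rho'$ is a defining function of $\om'$, then $\rho'\circ f$ is a defining function of $\om$.
\end{thm}

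Here is the idea of theorem \ref{main}. Suppose that $f$ has degree $d\ge2$. To a typical backward orbit of a strictly pseudoconvex point $y$ we attach a holomorphic half-plane in $\om$, the limit of the images of the normal lines. It is governed by the jet of an infinitesimal CR-automorphism, that is by a vector on which monodromy acts linearly. A theorem of Furstenberg and Zimmer makes this action essentially finite. An argument of Yomdin shows that most of the $d^k$ preimages of $y$ by $f^k$ lie in few components of the strictly pseudoconvex set. Hence exponentially many backward orbits give the same half-plane. Its lifts produce exponentially many points of one fibre of $f^k$, rather far from the boundary, and B\'ezout's theorem forbids this. The use of inverse branches on the boundary comes from \cite{O2}, and our way of counting them from Briend and Duval \cite{BD}.

Section \ref{prel} contains theorem \ref{hopf} and basic estimates on the iterates. In section \ref{proof} we prove theorem \ref{main}, admitting the statement on half-planes, which occupies sections \ref{reg} and \ref{labels}. Section \ref{example} shows that smoothness near an attracting strictly pseudoconvex point is not enough, so that theorem 1 of \cite{O2} needs a global hypothesis.

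\section{Preliminary remarks.}\label{prel}

Put $M=b\om$. Let $\sigma$ be its area measure, $\delta$ the distance to $M$, and $\rho$ a defining function on $\C^n$ equal to the signed distance near $M$. Let $\nu$ be the inner unit normal, $T=i\nu$, $H$ the complex tangent bundle, and $\theta$ the real form on $M$ with kernel $H$ such that $\theta(T)=1$. We write $\L$ for the Levi form, $\lambda$ for its determinant, and $S\ne\emptyset$ for the set of strictly pseudoconvex points. Constants $c,C$ never depend on the number of iterations.

We often use the Remez inequality \cite{BG}: if $P$ is a polynomial of degree at most $N$ on a real ball $B$, the set $\{|P|\le t\sup_B|P|\}$ has relative measure at most $C_Nt^{1/N}$.

\medskip\noindent{\it Proof of theorem \ref{hopf} :} Write $\rho'\circ f=u\rho$. The function $u$ is smooth, positive in $\om$, and $\partial\rho'\circ Df=u\,\partial\rho$ on $M$. Assume that $u(x)=0$. Choose coordinates with $x=f(x)=0$ and $\rho'=-\re w_n+O(|w|^2)$. Then $f_n=O(|z|^2)$.

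We first show that the holomorphic functions of $\om'$ extend near $0$, by a disc argument in the spirit of \cite{BR}. On $D=\{|\zeta|<\eps_0,\ \zeta\nu(0)\in\om\}$, put $g(\zeta)=f(\zeta\nu(0))$ and
$$g_a(\zeta)=g(\zeta)-g(t)+(bt^{3/2}-b\zeta^{3/2}+a)e_n,\qquad 0\le a\le\eps_0 .$$
The positive numbers $\eps_0,b,t$ are chosen small, in this order. Taylor's formula at $g(\zeta)$ gives
$$\rho'(g_a(\zeta))\le\rho'(g(\zeta))+b\re\zeta^{3/2}-bt^{3/2}-a+\tfrac1{10}(b|\zeta|^{3/2}+a)+Ct(t+|\zeta|),$$
and the last term is at most $\frac b{10}(t^{3/2}+|\zeta|^{3/2})$. The right-hand side is negative where $|\arg\zeta|\ge2\pi/5$, because there $\re\zeta^{3/2}\le-0.3|\zeta|^{3/2}$. It is negative on the rest of $bD$, where $\rho'\circ g$ is bounded away from $0$. For $a=\eps_0$ it is negative on all of $\overline D$. Since $g_a(t)=ae_n$, the continuity principle gives the extension.

In particular, the coefficients of $Q_j(w,Z)=\prod_{f(z)=w}(Z-z_j)$ extend near $w=0$. As $Q_j(f(z),z_j)=0$, the formal ideal generated by the components of $f$ at $0$ contains a power of each $z_j$. The Taylor series of $f$ is thus a finite formal map. If $b\om'$ has finite Kohn type at $0$, such a map is transversal by a theorem of Ebenfelt and Rothschild \cite{ER}, that is $u(0)\ne0$.

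Otherwise there are formal coordinates, tangent to the given ones, in which $\rho'=\re(w_nE)$ with $E(0)=-1$. By finiteness, the last component of $f$ in these coordinates is not zero. Let $P$ be its lowest homogeneous part, of degree at least $2$. The lowest part of $\rho'\circ f$ is $-\re P$, so the harmonic polynomial $\re P$ is non-negative on a half-space. Hopf's classical lemma forces its degree to be $1$, a contradiction.\cqfd

From now on, $\om$ and $f$ are as in theorem \ref{main}, and we assume that $f$ has degree $d\ge2$. Extend $f$ to a smooth compactly supported map on $\C^n$. The function $u=\rho\circ f/\rho$ is smooth and positive near $\overline\om$. Let $J_m$ be the Jacobian of $f^m$ and $u_m=\prod_{i<m}u\circ f^i$. On $M$ we have $Df\,\nu-u\nu\in H$ and
\begin{equation}\label{basic}
(f^m)^*\theta=u_m\theta,\qquad \L(Df^ma)=u_m\L(a),\qquad |J_m|^2\,\lambda\circ f^m=u_m^{n+1}\lambda .
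\end{equation}
So $f$ is a local diffeomorphism from $S$ to $S$, and the non-critical preimages of points of $S$ are in $S$. At a critical point the kernel is a complex subspace of $H$. By \cite[3.4.3]{Fe}, the critical values of $f^m_{|M}$ form a compact set of Hausdorff dimension at most $2n-3$. The other points of $M$ have $d^m$ preimages.

The following estimate will give the final contradiction.

\begin{lemma}\label{valence}
Fix $\eps>0$. Put $s=e^{-\eps k}$, $\om_s=\{z\in\om,\ \delta\ge s\}$ and $\eta=\exp(-k^4s^{-2n})$. For $k$ large:
\begin{enumerate}
\item[(i)] the set $E_k=\om_s\cap\{|J_k|\le2\eta\}$ has volume at most $e^{-ck^3}$;
\item[(ii)] a fibre of $f^k$ has at most $s^{-C_1}$ points in $\om_s\cap\{|J_k|\ge\eta\}$, where $C_1=2n^2+2n+1$.
\end{enumerate}
\end{lemma}
\pf By (\ref{basic}), $|J_k|\ge e^{-Ck}$ on a fixed piece of $S$. Lewy's extension theorem, applied to $1/J_k$, gives the same bound at a fixed interior point. The non-negative superharmonic function $Ck-\log|J_k|$ therefore has integral $O(k)$ on $\om$, hence mean value $O(ks^{-2n})$ on the balls of radius $s/2$ centred in $\om_s$. The uniform exponential integrability of plurisubharmonic functions \cite[4.4.5]{Ho} gives (i).

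Cover $\om_s$ by $O(s^{-2n})$ balls of radius $s/8$ centred in $\om_s$. Around a point as in (ii), with image $y$, Cauchy's estimates show that $f^k$ is injective on a ball of radius $c\eta s^{n+1}$. They also give $|f^k-y|\ge c'\eta^2s^{2n}$ on the sphere of half this radius. On each ball of the cover, doubled, a Taylor polynomial $P$ of degree $N=O(\log(1/\eta s))$ approximates $f^k$ better than this. By Rouch\'e's theorem, the points as in (ii) in that ball give distinct isolated solutions of $P=y$. By B\'ezout's theorem there are at most $N^n$ of them.\cqfd

Next, the iterates are almost polynomial at the scale given by their normal derivative.

\begin{lemma}\label{forward}
Fix $\eps>0$ and an integer $N$. Let $m$ be large, $l\le m$, $x\in M$ and $U=\max_{0\le i\le l}u_i(x)$. On the ball $B(x,e^{-\eps m}/U)$, for $i\le l$ and $1\le a\le N$,
$$|f^i-f^i(x)|\le e^{-\eps m/4},\qquad \tfrac12\le u_i/u_i(x)\le2,\qquad \|D^af^i\|\le(e^{\eps m}U)^a .$$
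\end{lemma}
\pf Put $r_i=e^{-\eps(m+i)/3}/U$. We prove by induction that $|\rho\circ f^i|\le C_\eps e^{-\eps m/3}$ on $B(x,r_i)$.

Assume this for the indices less than $i$, and let $j\le i$. The form $\bar\partial f$ vanishes to infinite order on $\overline\om$, while the derivatives of order $a$ of the iterates are at most $e^{C_am}$. By the chain rule, $\bar\partial f^j$ is thus at most $1$ in $C^{N+1}$ on $B(x,r_j)$, for $m$ large. As $f^j$ is bounded, interior elliptic estimates give $\|D^af^j\|\le Cr_j^{-a}$ on $B(x,r_j/2)$. Hence $|f^j(z)-f^j(x)|\le C|z-x|/r_j$ on $B(x,r_j)$. For $z\in B(x,r_i)$ we get
$$|\log u_i(z)-\log u_i(x)|\le C\sum_{j<i}r_i/r_j\le C'_\eps .$$
Since $\rho\circ f^i=u_i\rho$, this closes the induction. The statement follows from the same estimates on the smaller ball.\cqfd

Finally, a {\it backward orbit} of $y\in S$ is a sequence with $x_0=y$ and $f(x_{j+1})=x_j$. We put $U_m=u_m(x_m)$. For almost every $y$, we draw backward orbits by choosing at each step one of the $d$ preimages with equal probabilities. If $y$ is distributed according to $\sigma$, the law of $x_m$ is
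\begin{equation}\label{mu}
\mu_m=d^{-m}\frac{|J_m|^2}{u_m}\,\sigma=d^{-m}\frac{u_m^n\lambda}{\lambda\circ f^m}\,\sigma\qquad\text{on }f^{-m}(S).
\end{equation}
Call $x\in f^{-m}(S)$ {\it expanding} if $u_m^n\lambda\ge d^{m/2}$ at $x$. Over a compact subset of $S$, the other points have measure $O(d^{-m/2})$. So $x_m$ is almost surely expanding for all large $m$. There are $c_0,C_0>0$ such that, at an expanding point and for $m$ large,
\begin{equation}\label{exp}
e^{2c_0m}\le u_m\le e^{C_0m},\qquad\lambda\ge e^{-C_0m},\qquad|J_m|\ge1 .
\end{equation}

\section{Proof of theorem \ref{main}.}\label{proof}

Given a backward orbit and $j\le m$, put $W_{j,m}(\zeta)=f^{m-j}\big(x_m+\zeta\nu(x_m)/U_m\big)$.

\begin{lemma}\label{shadow}
If $t>0$ and $t/U_m$ is small, then $|W_{j,m+1}(t)-W_{j,m}(t)|\le C(t/U_m)^{1/2}$.
\end{lemma}
\pf Put $b=t/U_m$. Then $W_{m,m+1}(t)=x_m+b\nu(x_m)+w$, where $w=O(b)$ has complex normal component $O(b^2)$. The disc $x_m+b\nu(x_m)+\zeta w$, $|\zeta|<cb^{-1/2}$, lies in $\om$. Apply Cauchy's estimate to $f^{m-j}$ on this disc.\cqfd

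By Vitali's theorem, $W_{j,m}$ converges almost surely to a holomorphic map $W_j$ on the half-plane $\{\re\zeta>0\}$. We have $f^j\circ W_j=W_0$, and $W_j(t)\to x_j$ as $t\to0^+$. The central fact is that many backward orbits share the same $W_0$.

\begin{prop}\label{central}
For almost every $y\in S$ there is a measurable map $A$, the {\rm label}, from the backward orbits of $y$ to a projective space, with the following properties.
\begin{enumerate}
\item[(i)] Outside a null set, two backward orbits with the same label have the same $W_0$.
\item[(ii)] Let $m^k_x$ be the law of the label given $x_k=x$. There is $N(y)<\infty$ such that, for every $k$ and every component $S'$ of $S$, the measures $m^k_x$, $x\in f^{-k}(y)\cap S'$, take at most $N(y)$ values.
\end{enumerate}
\end{prop}

We admit this for now. Property (ii) is useful because few components matter, an observation of Yomdin \cite{Yo}.

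\begin{lemma}\label{few}
For every $\eps>0$ and $k$ large, at most $e^{\eps k}$ components of $S$ meet $\{\lambda\ge e^{-C_0k}\}$.
\end{lemma}
\pf Put $b=e^{-C_0k}$ and cover $M$ by $O(b^{-(2n-1)/N})$ coordinate cubes of side $b^{1/N}$. On each cube, $\lambda$ is within $b/4$ of a polynomial $P$ of degree $N$. The set $\{P\ge b/2\}$ has at most $C_N$ components in the cube. The Levi form has constant signature on each of them. Take $N$ large.\cqfd

Fix $\eps>0$ with $2n\eps<\log2$ and $(C_1+2)\eps<\log d$, and let $s,\eta$ be as in lemma \ref{valence}. Draw $y$ uniformly in a set of positive measure on which $N(y)$ is bounded. Almost surely, there are infinitely many $k$ such that
$$x_j\text{ is expanding and }U_j\ge U_k\text{ for all }j\ge k .$$
The probabilities of these events are not summable. So for infinitely many $k$ there is a number $U_*$ such that the event $G_k$, where in addition $U_*\le U_k\le2U_*$, has probability at least $k^{-4}$. Put $\tau=U_*e^{-\eps k/2}$. On $G_k$, for $j\ge k$,
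\begin{equation}\label{tau}
\tau/U_j\le\min(e^{-\eps k/2},e^{C_0k-2c_0j})\le e^{-\eps_1j},
\end{equation}
where $\eps_1>0$ depends on $\eps$. By lemma \ref{shadow}, for $0<t\le2\tau$ and $k\le j\le m$,
\begin{equation}\label{close}
|W_{j,m}(t)-W_j(t)|\le Ce^{-\eps_1m/2},\qquad|W_{j,m}(t)-x_j|\le Ce^{-\eps_1j/2}.
\end{equation}
Therefore
$$\delta(W_{k,m}(t))=\frac t{U_m}\prod_{k<j\le m}u(W_{j,m}(t))=(1+o(1))\frac t{U_k}.$$
In particular $W_{k,m}(t)$ and $W_k(t)$ lie in $\om_s$ for $t\in[\tau,2\tau]$.

\begin{lemma}\label{nondeg}
Draw also $t$ uniformly in $[\tau,2\tau]$. The probability that $G_k$ holds and $|J_k(W_k(t))|<\eta$ is $O(k^{-10})$.
\end{lemma}
\pf Put $m=2^kk$. By (\ref{close}) and the choice of $\eps$, the event implies $W_{k,m}(t)\in E_k$.

Fix an orbit in $G_k$. For $j=k,2k,4k,\dots,m/2$, put $g_j(t)=J_j(W_{2j,m}(t))$. By (\ref{exp}), $|g_j(0)|\ge e^{-Cj}$. We claim that, for any $C'$, the function $g_j$ is within $e^{-C'j}$ of a polynomial of bounded degree on $[0,2\tau]$.

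By (\ref{close}), we may replace $m$ by $m'=\min(m,Bj)$ for a large constant $B$. Then $g_j$ is a product of $j$ factors $J_1\circ f^i$, with $i<m'-j$, restricted to a segment issued from $x_{m'}$. Apply lemma \ref{forward} at $x_{m'}$, with parameters $m'$, $l=m'-j$ and $\eps_1/2B$. By (\ref{tau}), the segment is shorter than the radius of that lemma by a factor $2e^{-\eps_1j/2}$. Taylor's formula gives the claim.

By the Remez inequality, $|g_j(t)|\ge j^{-C}|g_j(0)|$ outside a set of $t$ of relative measure $j^{-10}$. Multiply these inequalities. Outside a set of relative measure $O(k^{-10})$, the point $z=x_m+t\nu(x_m)/U_m$ satisfies
$$|J_{m-k}(z)|\ge e^{-Ck^2}|J_{m-k}(x_m)|,\qquad\text{hence}\qquad|J_m(x_m)|\le e^{Ck^2}|J_{m-k}(z)| .$$
It remains to bound the probability that this holds and $f^{m-k}(z)\in E_k$. Use (\ref{mu}) and the change of variables $(x_m,t)\mapsto z$, for which $dt\,d\sigma\asymp U_m\,d\!\vol$. We find at most
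$$e^{Ck^2}d^{-m}\int_{f^{-(m-k)}(E_k)}|J_{m-k}|^2\le e^{Ck^2}\vol(E_k),$$
which is negligible by lemma \ref{valence}.\cqfd

We can now conclude. Call an orbit {\it admissible} if it is in $G_k$, lies outside the null set of proposition \ref{central}, and satisfies $|J_k(W_k(t))|\ge\eta$. For some $t$ and some $y$, the admissible orbits of $y$ have probability at least $k^{-5}$.

By proposition \ref{central} and lemma \ref{few}, the expanding points of $f^{-k}(y)$ split into $O(e^{\eps k})$ classes on which $m^k_x$ is constant. One class carries admissible orbits of probability at least $e^{-2\eps k}$. Integrating against the common law of this class, we find a label shared by admissible orbits through at least $d^ke^{-2\eps k}$ different points $x_k$.

These orbits have the same $W_0$. Their points $W_k(t)$ are thus in the fibre of $f^k$ over $W_0(t)$, and in $\om_s\cap\{|J_k|\ge\eta\}$. They are distinct: two lifts of $W_0$ which meet at a non-critical point coincide, so they have the same endpoint $x_k$. Lemma \ref{valence} gives $d^ke^{-2\eps k}\le e^{C_1\eps k}$, a contradiction. Hence $d=1$ and $f$ is an automorphism.\cqfd

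\section{Regularity of the inverse branches.}\label{reg}

We turn to proposition \ref{central}. The first task is to bound the inverse branches of $f^m$ on the boundary, outside a set so thin that typical paths avoid it. Fix $y_0\in\om$ and a compact set $K\subset S$.

\begin{lemma}\label{dip}
If $f^j(x)=y\in K$, then $u_j(x)\ge c|y-f^j(y_0)|^{2n+2}$. The accumulation points of $(f^j(y_0))$ in $S$ form a null set.
\end{lemma}
\pf Truncating the real part of the Levi polynomial, we get a plurisubharmonic function $\psi_y\le-c|z-y|^2$ on $\om$. It is smooth near $y$, vanishes at $y$, and has bounded gradient there. Put $b=|y-f^j(y_0)|$. By Cauchy's estimate, $\psi_y\circ f^j\le-cb^2$ on a ball of radius $cb$ around $y_0$. Hopf's lemma at $x$ gives the first assertion.

If a subsequence of $f^j(y_0)$ tends to $y\in S$, the maximum principle for $\psi_y\circ f^j$ shows that it tends to $y$ at every point of $\om$. Evaluating at $f(y_0)$, we get $f(y)=y$. The fixed points form a null set of $M$ because $f\ne\mathrm{Id}$.\cqfd

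Let $K_m$ be $K$ minus the balls $B(f^j(y_0),m^{-3})$, $j\le m$. Then
\begin{equation}\label{umax}
\max_{i\le m}u_i\le m^Cu_m\qquad\text{on }f^{-m}(K_m).
\end{equation}
Fix an integer $a_0\ge30$. From now on $\eps>0$ is a new small parameter, and $R=e^{\eps m}$. For $x\in f^{-m}(K_m)$, let $y=f^m(x)$ and let $B_y$ be the ball of $M$ of centre $y$ and radius $1/R$. Call $x$ {\it regular} if it is expanding, if the inverse branch $h_m$ of $f^m$ through $x$ is defined on $B_y$, and if the maps $h_j=f^{m-j}\circ h_m$ satisfy
$$\|D^ah_j\|\le R^a/m^2\quad\text{on }B_y,\qquad 1\le a\le a_0,\quad1\le j\le m .$$

\begin{prop}\label{regular}
There is $\kappa>0$ such that, for $\eps$ small and $m$ large, the non-regular points of $f^{-m}(K_m)$ have $\mu_m$-measure at most $R^{-1-\kappa}$.
\end{prop}
\pf We may discard the non-expanding points. Choose $N_0\ge2$ with $2c_0N_0>C_0+1$, and put $\kappa_0=1/N_0$. Define $r$ by $R=r^{-1-\kappa_0/4}$, and put $s=r^{\kappa_0/20}$. Let $N$ be a large integer depending on $\eps$.

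\smallskip\noindent{\it Interior points.} Fix finitely many directions $\xi$ on which no non-zero homogeneous polynomial of degree at most $N$ vanishes identically. For $b\le s/100$, let $\B_b$ be the set of $z\in\om$ with $\delta(f^m(z))\ge s/10$ at which the local inverse of $f^m$ fails to extend to one of the discs $f^m(z)+\{|\zeta|<b\}\xi$. For $b>s/100$, put $\B_b=\om$. At the points with $\delta\circ f^m\ge s/10$ outside $\B_b$, Cauchy's estimates give $\|D^ah_j\|\le Cb^{-a}$ for $a\le N$ and $j\le m$. We claim that
\begin{equation}\label{inter}
\int_{\B_b}|J_m|^2\le Cm\,d^mb^2s^{-2}.
\end{equation}
Put $\Delta(y)=\prod_{f^m(z)=y}J_m(z)$. Over a generic disc, the number of branches which fail to extend is at most twice the number of zeros of $\Delta$, by the Riemann--Hurwitz formula (as in \cite{BD}). Moreover $|J_m|\le e^{Cm}$ and $\int_\om\sum_{f^m(z)=y}|J_m(z)|^{-2}=\vol(\om)$. So $\log|\Delta|$ has $L^1$-norm $O(md^m)$, and its Laplacian has mass $O(md^ms^{-2})$ on $\{\delta\ge s/20\}$. Integrating the number of zeros over the centre of the disc gives (\ref{inter}).

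\smallskip\noindent{\it Jets on the boundary.} By Besicovitch's theorem, the expanding points are covered with bounded overlap by balls $B_i=B(p_i,s/V_i)$, where $p_i$ is one of them and $V_i=u_m(p_i)$. By (\ref{umax}) and lemma \ref{forward}, $u_m\asymp V_i$ on $B_i$ and $f^m(B_i)$ is tiny. Moreover, any fixed polynomial in the derivatives of the iterates is, on $B_i$, within $e^{-C'm}$ of a holomorphic polynomial of bounded degree. Here $C'$ is as large as we like. Since $J_i^*=\sup_{B_i}|J_m|\ge1$, these errors are negligible below.

Let $B_i^+\subset B_i$ be the ball of centre $p_i+s\nu(p_i)/2V_i$ and radius $s/4V_i$. On it, $\delta\circ f^m\ge s/10$. Let $b_i$ be the largest power of $2$ such that $\B_{b_i}$ fills at most half of $B_i^+$. By the Remez inequality,
\begin{equation}\label{rem}
J_i^{*2}\vol(B_i)\le C\int_{B_i\cap\B_{2b_i}}|J_m|^2 .
\end{equation}
Each derivative of order $a$ of $h_j$ at $f^m(z)$ has the form $P(z)/J_m(z)^{2a}$, with $P$ a polynomial in the derivatives of $f^m$ and $f^{m-j}$. We have $|P|\le Cb_i^{-a}J_i^{*2a}$ on half of $B_i^+$, hence on $B_i$. So at a point $x\in M\cap B_i$,
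\begin{equation}\label{jets}
\|D^ah_j\|\le Cr^{-a}\qquad(a\le N,\ j\le m)
\end{equation}
unless $|J_m(x)|^2\le tJ_i^{*2}$, where $t=\min(1,r/b_i)$.

Let us measure this exceptional set. On $M\cap B_i$ we have $|J_m|^2\asymp V_i^{n+1}\lambda$ by (\ref{basic}). Also $J_i^*\le C\sup_{M\cap B_i}|J_m|$, because a piece of real hyperplane is a uniqueness set for holomorphic polynomials. Now $B_i$ has radius at most $e^{-2c_0m}$. So $\lambda$ is within $e^{-(C_0+1)m}$ of a polynomial of degree $N_0$ on $M\cap B_i$, and {\it this degree does not depend on $\eps$}. The exceptional set thus has relative area at most $Ct^{\kappa_0}$. Its $\mu_m$-measure is at most $Cd^{-m}t^{1+\kappa_0}s^{-1}J_i^{*2}\vol(B_i)$. Summing with (\ref{rem}) and (\ref{inter}), we see that (\ref{jets}) fails on a set of measure at most
$$Cms^{-3}\sum_{b=2^{-l}}b^2\min(1,r/b)^{1+\kappa_0}\le Cms^{-3}r^{1+\kappa_0}=o(R^{-1-\kappa_0/3}).$$

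\smallskip\noindent{\it From jets to balls.} Assume (\ref{jets}) at $x$. In charts of $M$, let $\hat h_j$ be the Taylor polynomial of order $N$ of $h_j$ at $y$, with $\hat h_0=\mathrm{Id}$. On the ball of radius $2/R$ we have $\|D^a\hat h_j\|\le Cr^{-a}$. The difference $f\circ\hat h_{j+1}-\hat h_j$ vanishes to order $N$ at $y$, so its $C^{a_0}$-norm on this ball is $O(r^{-a_0+\kappa_0(N+1-a_0)/4})$. The iterates have $C^{a_0+1}$-norm at most $e^{Cm}$. For $N$ large, a telescoping sum gives $f^{m-j}\circ\hat h_m-\hat h_j=O(e^{-m})$ in $C^{a_0}$. In particular $f^m\circ\hat h_m$ is close to the identity. The map $h_m=\hat h_m\circ(f^m\circ\hat h_m)^{-1}$ shows that $x$ is regular.\cqfd

\section{Labels and their monodromy.}\label{labels}

For a vector field $v$ on $M$ transverse to $H$, let $Q(v):H^{1,0}\to H^{0,1}$ send $Z$ to the component of $[v,Z]$ in the splitting $\C TM=H^{1,0}\oplus H^{0,1}\oplus\C v$. This tensor is natural under CR-diffeomorphisms, and $Q(gv)=gQ(v)$. A real function $\varphi$ on $S$ defines a contact field $X_\varphi$ by $\theta(X_\varphi)=\varphi$ and $i_{X_\varphi}d\theta=-d\varphi$ on $H$. The formula $\K\varphi=Q(X_\varphi)$ defines a linear operator of order $2$, whose kernel gives the infinitesimal CR-automorphisms. It has the following classical property.

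\begin{lemma}\label{conn}
There is a linear connection $\nabla$ on the bundle of $4$-jets of functions on $S$ such that $|\nabla j^4\varphi|\le C|j^8\K\varphi|$ on compact sets.
\end{lemma}
\pf Use coordinates in which $S$ osculates the Heisenberg group, with the usual weights $1$ and $2$. Then $\K$ is the Heisenberg operator, which lowers weights by $2$, plus terms which lower them less. The polynomials killed by the Heisenberg operator have weight at most $4$ \cite{CM}. Looking at the term of lowest weight, we see that the terms of weight $\le10$ of $\varphi$ are determined by those of weight $\le4$ and by the terms of weight $\le8$ of $\K\varphi$. An injective bundle map has a smooth left inverse. So the fifth derivatives of $\varphi$ are locally smooth linear combinations of $j^4\varphi$ and $j^8\K\varphi$. Dropping the latter defines $\nabla$ locally, and a partition of unity defines it globally.\cqfd

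Let $\alpha=i_Td\theta$. For a regular point $x$, put on $B_y$
$$h=h_m,\qquad U=u_m\circ h,\qquad v=\frac{(f^m)_*T}U,\qquad\beta_m=d\log U-h^*\alpha .$$
The function $U$ is constant up to a bounded factor, and $|\beta_m|\le CR/m$. From $h^*\theta=\theta/U$ we get $\theta(v)=1$ and
\begin{equation}\label{beta}
\beta_m=-i_vd\theta+(v\log U)\,\theta .
\end{equation}
So $\beta_m$ and $v$ are $O(R^C)$ in $C^{25}$. Writing a unit vector $\xi$ as a vector of $H$ plus $\theta(\xi)v$, we get
\begin{equation}\label{null}
Dh\,\xi=a+\theta(\xi)T/U,\qquad a\in H,\qquad|a|\le R^C,\qquad\L(a)\le R^C/U .
\end{equation}
We call a quantity {\it small} if it is $O(e^{-cm})$, with $c>0$ independent of $\eps$ once $\eps$ is small enough. Multiplying by $R^C$ preserves smallness. By interpolation, a tensor which is small on $B_y$ and $O(R^C)$ in $C^{22}$ is small in $C^{11}$.

\begin{lemma}\label{small}
On $B_y$, $Q(v)$ and $\beta_m-\beta_{m-1}$ are small.
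\end{lemma}
\pf We have $Q(v)=U^{-1}Df^m\circ Q(T)\circ Dh$, and $\|Df^m_{|H}\|\le C\sqrt U$ by (\ref{basic}). This proves the first point.

Write $Df\,T=uT+w$ with $w\in H$. Contracting $f^*d\theta=du\wedge\theta+u\,d\theta$ with $T$ gives
$$d\log u-\alpha+f^*\alpha=(T\log u)\,\theta-u^{-1}d\theta(w,Df\,\cdot).$$
The pull-back of the left-hand side by $h_m$ is $\beta_m-\beta_{m-1}$. The pull-back of the right-hand side is $O(R^CU^{-1/2})$. This follows from (\ref{null}) for $h_{m-1}$ and the Cauchy--Schwarz inequality for the Levi form at $h_{m-1}(\cdot)\in S$.\cqfd

We also need $\beta_m$ to be almost closed. For $n\ge3$ this requires a quantitative form of finite type.

\begin{lemma}\label{disc}
Let $p\in M$ be of finite type. There are $\gamma>0$ and a neighbourhood $V$ of $p$ such that every holomorphic map $\phi$ from the unit disc to $B(\phi(0),1)$, with $\phi(0)\in V\cap M$ and $|\rho\circ\phi|\le b$, satisfies $|\phi'(0)|\le Cb^\gamma$.
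\end{lemma}
\pf Let $k$ be large. Write the Taylor polynomial of order $k$ of $\rho$ at $x\in M$ as $\re g_x+|F_x|^2-|G_x|^2$. Here $g_x,F_x,G_x$ are holomorphic polynomial maps which vanish at $x$ and depend continuously on $x$. By \cite{DA}, for every unitary matrix $O$, the ideal $(g_p,F_p-OG_p)$ has codimension at most some $D$ independent of $k$ and $O$. Apply the Weierstrass preparation theorem with the coefficients as parameters, the Cayley--Hamilton theorem, and the compactness of the unitary group. For $x$ near $p$ and every $O$, we get monic polynomials $Q_i$ of degree at most $D$ with
$$|Q_i(z_i)|\le C\big(|g_x|+|F_x-OG_x|\big)\qquad\text{near }p .$$
A connected set on which the right-hand side is at most $b'$ thus has diameter $O(b'^{1/D})$.

Take $x=\phi(0)$ and restrict $\phi$ to the disc of radius $r=b^{1/(k+1)}$. There, the Taylor polynomial composed with $\phi$ is $O(b)$. By the two-constants theorem, its polarization is $O(b^{\gamma_0})$ on the bidisc of radius $r/2$, with $\gamma_0>0$ absolute. Hence $g_x\circ\phi=O(b^{\gamma_0})$, and the Gram kernels of $F_x\circ\phi$ and $G_x\circ\phi$ agree up to $O(b^{\gamma_0})$. By polar decomposition, $(F_x-OG_x)\circ\phi=O(b^{\gamma_0/2})$ on the disc of radius $r/4$, for some unitary $O$. So $r|\phi'(0)|\le Cb^{\gamma_0/2D}$. Take $k>4D/\gamma_0$.\cqfd

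\begin{lemma}\label{closed}
If $a_0$ is large enough, $d\beta_m$ is small on $B_y$ for all regular points $x$ outside a set of small measure.
\end{lemma}
\pf We have $d\beta_m=-h^*d\alpha$. For sections $a,b$ of $H$, the computation of Boas and Straube \cite{BS} reads
$$d\alpha(a,b)=T\big(d\theta(a,b)\big)-d\theta(a',b)-d\theta(a,b'),$$
where $a',b'$ are the components in $H$ of $[T,a]$ and $[T,b]$. Take $a,b$ as in (\ref{null}), extended with constant coefficients in a smooth unitary frame. The last two terms are small by Cauchy--Schwarz. By polarization, it is enough to show that $T(\L(a))$ is small at $x'=h(y')$, for $y'\in B_y$ and $a=Dh\,\xi$ with $\xi\in H$, $|\xi|\le R^C$.

\smallskip\noindent{\it Case $n\ge3$.} The points of infinite type form a compact set \cite{DA}. Near this set $\L(a)$ is a non-negative smooth function, so $|T\L(a)|\le C|a|\sqrt{\L(a)}$ is small.

Away from this set, lemma \ref{disc} holds with a uniform $\gamma$. Choose $N\ge2/\gamma$ and $a_0>N$. Let $r=U^{-1/(N+1)}$, and let $\phi$ be the Taylor polynomial of order $N$ of the formal holomorphic curve $\zeta\mapsto h(y'+r\zeta\xi)$. Its coefficients are controlled by the tangential derivatives of $h$. The formal identity $\rho\circ h=\rho/U$ gives $|\rho\circ\phi|\le R^C/U$. Hence $r|a|\le R^CU^{-\gamma}$, so $a$ is small, and so is $T\L(a)$.

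\smallskip\noindent{\it Case $n=2$.} Here $T\L(a)=|a|^2\,T\lambda$. Fix a small $c_1>0$ and put $\Lambda=e^{3c_1m}$. Suppose that $|T\L(a)|\ge e^{-2c_1m}$ at some point $x'$. Then $|a|^2\ge ce^{-2c_1m}$. So $U\lambda=U\L(a)/|a|^2\le\Lambda$ and $|T\lambda|\ge1/\Lambda$ at $x'$. The lower bounds on $|a|$ and $|T\lambda|$ persist, up to a factor $2$, on the image of a ball of radius $\Lambda^{-2}$ in $B_y$. This image lies in
$$Z=\{0<u_m\lambda\le C\Lambda,\ |T\lambda|\ge1/2\Lambda\}.$$
By Fubini's theorem, the points $x$ in question have measure at most $C\Lambda^6\mu_m(Z)$, with $Z$ restricted to the preimage of a compact neighbourhood of $K$ in $S$.

On a flow line of $T$ of length $1$, the set $\{|T\lambda|\ge1/2\Lambda\}$ is covered by $O(\Lambda)$ intervals on which $|T\lambda|\ge1/4\Lambda$. So the part of $Z$ where $V\le u_m\le2V$ has area $O(\Lambda^3/V)$. On it, the density (\ref{mu}) is $O(d^{-m}V\Lambda)$. There are $O(m)$ dyadic values of $V$. The total measure is $O(md^{-m}\Lambda^{10})$, which is small for a suitable $c_1$.\cqfd

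Call {\it good} the regular points at which $d\beta_m$ is small on $B_y$. Fix $\eps$ small enough. The other points of $f^{-m}(K_m)$ have measure $O(R^{-1-\kappa})$. Let $\log\varphi$ be the primitive of $\beta_m$ along the geodesic rays of $M$ issued from $y$, and put
$$A_m=j^4_y\varphi .$$
At a good point, $d\log\varphi-\beta_m$ is small in $C^{10}$. By (\ref{beta}), so is $X_\varphi/\varphi-v$. Lemmas \ref{conn} and \ref{small} then give
\begin{equation}\label{par}
\nabla j^4\varphi\text{ is small on }B_y,\qquad A_m-A_{m-1}\text{ is small}.
\end{equation}
If $y'\in B_y$ and $h(y')$ is good too, its vector $A_m$ equals $j^4_{y'}\varphi/\varphi(y')$ up to a small error, because both are read on the $3$-jet of $\beta_m$.

By lemma \ref{dip}, almost every $y\in S$ is at positive distance from the orbit of $y_0$. By the Borel--Cantelli lemma, $x_m$ is almost surely good for all large $m$. So $A_m$ converges almost surely to a $4$-jet $A$, whose value at $y$ is $1$. This jet, viewed in the projective space of $4$-jets at $y$, is the {\it label}.

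For almost every $x\in S$, the law $m^k_x$ of the label of $(f^k(x),\dots,x,x_{k+1},\dots)$ is now defined. Let $P_\gamma$ be the parallel transport of $\nabla$ along a path $\gamma$.

\begin{lemma}\label{transport}
After a change on a null set, $m^k_{x'}=P_{f^k\circ\gamma}\,m^k_x$ for every piecewise smooth path $\gamma$ in $S$ from $x$ to $x'$.
\end{lemma}
\pf Work in a small chart of $S$ on which $f^k$ is injective. Fix a short vector $z$, and let $\gamma_x$ be the image by $f^k$ of the segment $[x,x+z]$. For $x$ outside a set of measure $o(1)$, this path lies in $K_m$, where $K$ is a suitable compact set.

Mark $O(R)$ equally spaced times, so that consecutive marked points are at distance less than $1/2R$. Lift $\gamma_x$ by $f^m$, starting from a point of $f^{-(m-k)}(x)$. As long as the lifted marked points are good, the lift continues to the next one. The map from the starting point to this next point is injective and distorts $\mu_m$ by a bounded factor. So the starting points which meet a non-good marked point have measure $O(R\cdot R^{-1-\kappa})=o(1)$.

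For the other ones, (\ref{par}) shows that the final $A_m$ is projectively within $o(1)$ of the transport of the initial one. Letting $m\to\infty$, we get $m^k_{x+z}=P_{\gamma_x}m^k_x$ for almost every $x$. By Fubini's theorem, $m^k$ agrees almost everywhere with a continuous family. This family satisfies the identity on all short segments, hence on all paths.\cqfd

\noindent{\it Proof of proposition \ref{central} (ii) :} Take $y$ generic, so that lemma \ref{transport} describes the true conditional laws at all its preimages. Let $\Gamma$ be the holonomy group of $\nabla$ at $y$. A loop in $S$ which avoids the critical values of $f^k$ lifts to $d^k$ paths in $S$. Its holonomy therefore permutes the measures $m^k_x$, $x\in f^{-k}(y)$. The critical values have codimension at least $2$, so by approximation all of $\Gamma$ permutes these measures.

The stabilizer of a probability measure on a real projective space is a real algebraic group (Furstenberg and Zimmer, \cite[theorem 3.2.4]{Zi}). Let $G_k$ be the common stabilizer of the $m^j_x$, for $j\le k$ and $x\in f^{-j}(y)$. These algebraic groups decrease, so they equal some $G$ for $k$ large. Then $\Gamma\cap G$ has finite index $N(y)$ in $\Gamma$ and fixes every $m^k_x$. By lemma \ref{transport}, two preimages of $y$ in the same component of $S$ have laws in the same $\Gamma$-orbit.\cqfd

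\noindent{\it Proof of proposition \ref{central} (i) :} A $4$-jet $A$ determines a vector $X_A$ through its $1$-jet. Let $(c_A(t),A(t))$ solve the differential system
\begin{equation}\label{ode}
c'=X_{A(t)},\qquad\nabla_{c'}A(t)=0,\qquad c(0)=y,\quad A(0)=A .
\end{equation}
Let $\phi_t$ be the flow of $T$ and $c_m(t)=f^m(\phi_{t/U_m}(x_m))$. We first show that, almost surely, $c_m\to c_A$ uniformly near $0$.

We may assume that $|A|$ is bounded, and that $y$ stays in a compact subset of the interior of a set $K$ at positive distance from the orbit of $y_0$. Fix $t_0$ so that, for $|t|\le t_0$, the solutions of (\ref{ode}) with nearby data stay in the interior of $K$ and the value of $A(t)$ stays in $[1/2,2]$. Restrict to the points $x_m$ with $V\le U_m\le2V$, for a dyadic $V$. Mark the points $\phi_{ci/RV}(x_m)$, where $i$ is an integer and $c$ a small constant. There are $O(R)$ of them with $|t|\le t_0$.

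We have $c_m'=(U/U_m)\,v$ and $\beta_m(v)=v\log U$. So along $c_m$, the function $U/U_m$ is proportional to $\varphi$ up to a small error. As long as the marked points are good, (\ref{par}) shows that $c_m$ and $(U/U_m)A_m$ solve (\ref{ode}) up to a small error. By Gronwall's lemma they stay within $o(1)$ of the exact solution, up to the next marked point. Meanwhile, the logarithm of the density of $\mu_m$ along the flow line has derivative
$$(U/U_m)\big(\operatorname{div}v+\beta_m(v)\big)+O(1/U_m),$$
which is bounded in terms of $A_m$. So the points $x_m$ for which the first non-good marked point has a given index have measure $O(R^{-1-\kappa})$. Summing over the indices and the $O(m)$ values of $V$ gives $O(mR^{-\kappa})$, which is summable. The Borel--Cantelli lemma gives the convergence. It also gives $u_m\asymp U_m$ along the flow line.

Put $b_m=e^{-c_0m}$. The point $x_m+(b_m+it)\nu(x_m)/U_m$ is within $O(b_m/U_m)$ of $\phi_{t/U_m}(x_m)$. By (\ref{umax}) and lemma \ref{forward},
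$$W_{0,m}(b_m+it)\longrightarrow c_A(t)\qquad\text{uniformly for }|t|\le t_0 .$$
The maps $W_{0,m}$ are holomorphic and uniformly bounded on any fixed bounded part of $\{\re\zeta>b_m\}$, for $m$ large. By the two-constants theorem, two orbits with the same label have the same limit $W_0$.\cqfd

\section{A local hypothesis is not enough.}\label{example}

Theorem 1 of \cite{O2} states that a proper self-map of a bounded domain is an automorphism if one of its orbits accumulates at a smooth strictly pseudoconvex boundary point. For the domains and maps of theorem \ref{main} this now follows. For arbitrary bounded domains it fails.

\begin{prop}
There is a bounded domain in $\C^2$ with a proper self-map of degree $2$ having an orbit which converges to a smooth spherical boundary point.
\end{prop}
\pf The map $B(z)=2z-1/z$ is a proper self-map of degree $2$ of the upper half-plane $\mathbb H$. The limit $\Phi=\lim2^{-k}B^k$ exists on $\mathbb H\cup\{|z|>2\}$. It maps $\mathbb H$ to $\mathbb H$, is real for large real $z$, and satisfies $\Phi\circ B=2\Phi$ and $\Phi(z)=z+O(1/z)$. The map $f(z,w)=(B(z),\sqrt2\,w)$ is thus a proper self-map of degree $2$ of
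$$D=\{(z,w)\in\mathbb H\times\C,\ |w|^2<\im\Phi(z)\}.$$
The embedding $(\zeta,\omega)=\big(1/(z+i),\,w/(\Phi(z)+i)\big)$ makes $D$ bounded, and $f^k(i,0)$ tends to the origin in these coordinates. Near the origin, $\xi=1/(\Phi(z)+i)$ can replace $\zeta$ as a coordinate. The domain is then $\{|\omega|^2+|\xi|^2+\im\xi<0\}$, a ball.\cqfd

In this example the map to the ball constructed in \cite{O2} is $(\Phi(z),w)$. It has infinite degree, so the step which fails there is its properness.

\end{document}
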